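\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mthm}{Main Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\kk}{\mathbf k}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title[Fields of Definition in Large Rank]{Fields of Definition of $\GL_2\R$ Orbit Closures of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in every stratum of abelian differentials, a $\GL_2\R$ orbit closure of rank at least $25$ has field of definition $\Q$ or $\Q(\sqrt5)$. Apart from one quadratic field, this proves Mirzakhani's arithmeticity conjecture in large rank, with a threshold that does not depend on the genus. It follows that an algebraically primitive orbit closure of rank at least $25$ is a component of a stratum or a hyperelliptic locus.
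\end{abstract}

\section{Introduction}

Let $\Omega\M_g$ be the moduli space of holomorphic one-forms on closed Riemann surfaces of genus $g$. Fixing the orders of the zeros divides it into strata, and $\GL_2^+\R$ acts on each stratum. By theorems of Eskin--Mirzakhani \cite{EM}, Eskin--Mirzakhani--Mohammadi \cite{EMM} and Filip \cite{Fi}, every orbit closure $\M$ is an algebraic variety cut out in period coordinates by real linear equations. We call $\M$ an \emph{invariant subvariety}. The basic problem is to say which varieties occur.

Two invariants organize this problem. The \emph{rank} of $\M$ is half the dimension of the image of its tangent space in absolute cohomology. The \emph{field of definition} $\kk(\M)$ is the smallest field over which its linear equations can be written, and $\M$ is \emph{arithmetic} if this field is $\Q$. Wright \cite{Wfield} showed that $\kk(\M)$ is a number field and that
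\begin{equation}\label{E:Wright}
[\kk(\M):\Q]\cdot\rk(\M)\le g.
\end{equation}
In rank one the degree is unbounded, as the regular polygons show.

Mirzakhani conjectured that every orbit closure of rank greater than one is arithmetic, and that it comes from a covering construction; see \cite{Wcyl}. Apisa \cite{Ap} proved both statements in the hyperelliptic components of strata. In other strata both fail in rank two \cite{MMW,EMMW}, where there are examples defined over $\Q(\sqrt2)$ and $\Q(\sqrt5)$. No counterexample of larger rank is known. On the other hand, \eqref{E:Wright} says little when the genus is large compared to the rank. Our main result removes the genus from the question.

\begin{mthm}\label{M1}
Let $\M$ be an invariant subvariety of any stratum of abelian differentials. If $\rk(\M)\ge25$, then $\kk(\M)$ is $\Q$ or $\Q(\sqrt5)$.
\end{mthm}

\begin{remark}
This falls short of the arithmeticity conjecture in two ways. We have not excluded $\Q(\sqrt5)$, which enters at a single point, in Lemma~\ref{L:golden}. We also say nothing about ranks $3$ through $24$; the constant has not been optimized. The conjecture on covering constructions is not addressed.
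\end{remark}

An invariant subvariety is \emph{algebraically primitive} if equality holds in \eqref{E:Wright}.

\begin{cor}
An algebraically primitive invariant subvariety of rank at least $25$, in a stratum without marked points, is a component of the stratum or the hyperelliptic locus in a component.
\end{cor}
\begin{proof}
By Main Theorem~\ref{M1} its field has degree one or two. Apisa and Aulicino \cite{AA} classified the algebraically primitive invariant subvarieties of degree two, and all have rank at most two. So the rank is $g$, and the claim is the theorem of Mirzakhani and Wright \cite{MWfull} on full rank.
\end{proof}

The \emph{rel} of an invariant subvariety is the dimension of the kernel of the map from its tangent space to absolute cohomology. Degeneration can create rel even if $\M$ has none. The proof of Main Theorem~\ref{M1} rests on the fact that a nonarithmetic $\M$ can create very little. In the next statement a \emph{limit} is a possibly disconnected surface in the boundary of $\M$, as in Section~\ref{S:limits}. It is \emph{prime} if the part of the boundary containing it is not a product.

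\begin{mthm}\label{M2}
Let $\M$ have no rel, and let $Y$ be a prime limit of $\M$. If $\rel(Y)\ge3$, then every component of $Y$ lies in an arithmetic invariant subvariety. If $\rel(Y)\ge4$, then $\M$ is arithmetic.
\end{mthm}

\subsection{Relation to Previous Results}
Besides the hyperelliptic components \cite{Ap}, orbit closures of higher rank have been classified in genus three (see \cite{Ap3} and its references) and in rank at least $\frac g2+1$ \cite{AW}. For genus zero strata see \cite{Ap0}, and for recent work in genus four see \cite{SY}. Each of these results restricts the stratum or compares the rank with the genus. We know of no earlier bound on the degree of $\kk(\M)$ that holds in all strata and is independent of the genus.

We follow \cite{Ap} in studying $\M$ through cylinder deformations \cite{Wcyl} and through its boundary \cite{MW,CW}. The rigidity of cylinders in the boundary of a subvariety without rel was isolated in \cite{ApCR}. Pushing the height of a cylinder past zero is the overcollapsing technique used in \cite{AW,AA}. The invariance of the tangent space under the monodromy around a boundary point is due to Benirschke \cite{Be} and Benirschke--Dozier--Grushevsky \cite{BDG}.

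\subsection{Organization of the Paper and Remarks on the Proof}
Section~\ref{S:background} collects background and reduces to the case without rel. Section~\ref{S:limits} attaches to each marked point of a limit a \emph{weight}, which records how the point moves under rel. In Section~\ref{S:balance} we show that the weights are determined by the circumferences of cylinders. Section~\ref{S:moves} describes two ways of changing a cylinder diagram, and Section~\ref{S:three} proves Main Theorem~\ref{M2}.

The rest of the paper shows that a counterexample to Main Theorem~\ref{M1} would have a prime limit with rel four. Section~\ref{S:spares} finds a limit with rel one that remembers the field, together with many small cylinders that can be rotated. Section~\ref{S:golden} shows that this limit has a cylinder whose two ends move in the same direction. In Section~\ref{S:proof} we rotate the small cylinders against it to create three more dimensions of rel.

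\section{Background}\label{S:background}

Surfaces carry a finite set $\Sigma$ of marked points containing the zeros. We work on the normalization of an invariant subvariety, write $T\subset H^1(X,\Sigma;\R)$ for its real tangent space, and write $\pi$ for the projection to $H^1(X;\R)$. The space $\pi(T)$ is symplectic \cite{AEM}.

Parallel cylinders are \emph{equivalent} if they stay parallel on nearby surfaces of $\M$, and a \emph{class} is an equivalence class. Write $\gamma_j$ for the core curve of cylinder $j$, $\gamma_j^*$ for its dual and $h_j$ for its height. A \emph{twist vector} is a vector of $T$ in the span of the $\gamma_j^*$ for the horizontal cylinders.

\begin{thm}[Wright \cite{Wfield,Wcyl}]\label{T:W}
Let $\M$ consist of connected surfaces.
\begin{enumerate}
\item The field of definition of $\pi(T)$ is $\kk(\M)$, and the Galois conjugates of $\pi(T)$ are linearly independent.
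\item For any class $D$, the standard shear $\sum_{j\in D}h_j\gamma_j^*$ lies in $T$, and the ratios of the circumferences in $D$ generate $\kk(\M)$.
\end{enumerate}
\end{thm}

\begin{thm}[Mirzakhani--Wright \cite{MW}; see {\cite[Lemma 4.2]{ApCR}}]\label{T:MW}
If moreover $\M$ has no rel, then every twist vector is a combination of standard shears, and the moduli in a class are commensurable.
\end{thm}

\begin{thm}[{\cite{MW}, \cite[Theorems 1.2 and 1.3]{CW}}]\label{T:CW}
Suppose that a linear path in $\M$ shrinks some saddle connections and cylinders to points and converges to a possibly disconnected surface $Y$. Then $Y$ lies in an invariant subvariety whose tangent space $T_Y$ is the annihilator in $T$ of what was shrunk. This subvariety is a product of prime ones. Each component of $Y$ lies in an invariant subvariety whose tangent space is the restriction of $T_Y$. In the prime case, the absolute periods of any component locally determine those of the others.
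\end{thm}

The image of $T_Y$ in $H^1(Y)$ is again symplectic. Indeed, on a prime factor the intersection forms of the components are invariant forms on one absolutely irreducible local system \cite{Wfield}. They are therefore proportional, and the constants are ratios of areas.

We need the theorem of Smillie and Weiss for disconnected surfaces. The proof is theirs.

\begin{lem}\label{L:SW}
The horocycle orbit closure of a possibly disconnected surface contains a horizontally periodic surface.
\end{lem}
\begin{proof}
Horizontal saddle connections persist in the closure, at worst subdivided. Replace the surface by a point of the closure with as many of them as possible. Their lengths are then bounded below on its whole orbit closure $O$. Apply the nondivergence theorem of Minsky and Weiss \cite{MiWe} to each component. It gives a compact set whose interior meets every forward and backward half-orbit in $O$. Excursions outside this set have bounded length, since otherwise a limit of their starting points would have a half-orbit missing the interior. So $O$ is compact, and each component is horizontally periodic by \cite{SW}.
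\end{proof}

On a horizontally periodic surface, \emph{edges} are horizontal saddle connections and \emph{circles} are boundary components of cylinders. The surfaces with a given cylinder diagram and tangent space form a convex cone, which we call a \emph{cell}. A \emph{one-class surface} is a horizontally periodic surface whose twist vectors are the multiples of $\operatorname{Im}\omega$. For a field $F$, an \emph{$F$-junction} is an edge between two cylinders whose circumferences have ratio outside $F$. By Theorem~\ref{T:W}, a one-class surface in $\M$ has an $F$-junction exactly when $\kk(\M)\not\subset F$.

\begin{lem}\label{L:norel}
If an invariant subvariety of rank $r$ has field not contained in $F$, then so does an invariant subvariety of rank $r$ without rel.
\end{lem}
\begin{proof}
Take a horizontally periodic surface with no vertical saddle connection. Move $\operatorname{Im}\omega$ to an extreme ray of the cone of twist vectors with nonnegative coefficients. The result is a one-class surface, and it has an $F$-junction $e$.

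A nonzero vector of $T\cap\ker\pi$ is not a twist vector here, so it changes the lengths of some edges. Choose its sign so that $e$ does not get shorter. Starting from a generic point, move along it to a facet of the cell. Repeating this inside the facet, we reach a surface $Y$ on which $e$ survives and for which $T_Y$ is a complement to $T\cap\ker\pi$.

The space $T_Y$ is symplectic of dimension $2r$. It is prime because it has only one twist vector up to scale. By Theorem~\ref{T:CW}, the component containing $e$ lies in the required subvariety.
\end{proof}

\section{Limits and Their Cylinder Diagrams}\label{S:limits}

From now on $\M$ consists of connected surfaces, has no rel, and has rank $r$. So $T$ is symplectic, and we write $\iota$ for the intersection form.

\subsection*{Collapses and half-turns}
We say that $Y$ is a \emph{collapse} of $X=Y+v$ if, along the linear path $Y+\eps v$ with $\eps\downarrow0$, some horizontal saddle connections and horizontal cylinders shrink to points in proportion to $\eps$, and nothing else degenerates. The \emph{locus} of $Y$ consists of the surfaces reached from $Y$ along paths tangent to $T_Y\otimes\C$. We follow marked points and components along such paths. A \emph{limit} is a surface obtained from $\M$ by finitely many collapses and moves within loci.

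A path $Y_\tau$ in the locus of $Y$ \emph{lifts}, for small $\eps$, to the path $Y_\tau+\eps v$ in the locus of $X$ \cite[Proposition 2.6]{MW}. The shrunken part is carried along at the marked points. We always take $\operatorname{Im}v$ to be a twist vector of the shrinking cylinders. Then a horizontally periodic surface lifts to a horizontally periodic surface, with the same short edges and small cylinders as $X$. In particular every horizontally periodic limit is a collapse of a horizontally periodic surface of $\M$.

Let $2\pi a_p$ be the cone angle at a marked point $p$ of $Y$. The horizontal directions divide a neighborhood of $p$ into $2a_p$ \emph{corners}, alternately upper and lower. Each side of a short edge that faces a surviving cylinder lies in one of these corners. Lift the path $e^{i\tau}Y$, $0\le\tau\le\pi$, and rotate the result by $\pi$. We call this a \emph{half-turn}. It leaves $Y$ unchanged, moves every short edge to the next corner, and turns the small cylinders upside down.

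\subsection*{Weights}
Let $R=R_Y$ be the space of vectors in $T_Y$ that vanish on the absolute homology of $Y$. It is the radical of $\iota$ on $T_Y$. Put $\rel(Y)=\dim R$, and define the rank by $\dim T_Y=2\,\rk(Y)+\rel(Y)$.

Each $\rho\in R$ is the coboundary of a function $p\mapsto\rho_p$ on the marked points. We normalize it so that $\sum a_p\rho_p=0$ on every component, and put
\[ Q(\rho)=\sum_p a_p\rho_p^2 . \]
The \emph{weight} of $p$ is the functional $w_p\in R^*$ given by $\rho\mapsto\rho_p$. We write $\langle\cdot,\cdot\rangle$ for the inner product on $R^*$ dual to $Q$. For a saddle connection $\sigma$, let $\Delta(\sigma)$ be the difference of the weights of its ends.

A collapse of codimension one lowers rel by one if the shrinking saddle connections have $\Delta\ne0$. Otherwise it raises rel by one and lowers the rank by one.

\subsection*{Classes}
Let $Y$ be a horizontally periodic limit. Lifting to $\M$ groups its cylinders into classes. For a class $D$ there are constants $\kappa_j,\eta_j>0$ with $\sum_{j\in D}\kappa_j\eta_j=1$ such that cylinder $j$ has circumference $\kappa_jc_D$ and height $\eta_jh_D$. We regard $c_D$ as a linear function on $T$. It is dual under $\iota$ to $u_D=\sum_{j\in D}\eta_j\gamma_j^*$, so the $c_D$ are linearly independent on $T$. By Theorem~\ref{T:MW} the $u_D$ are a basis for the twist vectors of $T_Y$.

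If $Y$ is prime, then every class meets every component, since $u_D$ is nonzero in absolute cohomology. If the locus is a product, then restricting $\operatorname{Im}\omega$ to a factor shows that each class lies in one factor. So $Y$ is prime exactly when the graph of classes, joined when they share an edge, is connected.

The \emph{field} of a component is that of the subvariety given by Theorem~\ref{T:CW}. Suppose that a class $C$ meets the component. Then the field lies in $F$ if and only if the $\kappa_j$ of the cylinders of $C$ in the component have ratios in $F$. Indeed, in that case $u_C$ restricts to a multiple of a nonzero $F$-rational absolute class, and Theorem~\ref{T:W}(1) applies.

A component is \emph{wild} if its field is not contained in $\Q(\sqrt5)$, and a limit is wild if some component is. On a prime limit that is not wild, a choice of $C$ gives each component a \emph{scale}: the value of $\kappa_j$ modulo $\Q(\sqrt5)^\times$.

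We call $Y$ a \emph{chamber} if $\Delta=0$ on every edge. Then each circle has a weight, and each $\rho\in R$ is a twist vector $\sum_Ds_D(\rho)u_D$. The functional $s_D\in R^*$ is the \emph{gradient} of $D$. The weight of the top of cylinder $j$ exceeds that of its bottom by $\eta_js_D$. The class is \emph{neutral} if $s_D=0$. Since rel preserves the area of each component,
\begin{equation}\label{E:area}
\sum_Dc_Ds_D=0 .
\end{equation}
The same holds for any set of classes that shares no edge with the others. It also holds, with the same vectors $s_D$, for such a set of surviving classes on any collapse of $Y$.

We call $Y$ \emph{stable} if the length of each edge is, as a function on $T_Y$, a linear combination of the $c_D$. A stable surface is a chamber. Its \emph{length cone} is the set of $(c_D)$ for which all edges have nonnegative length. Each nonzero face of this cone gives a stable collapse.

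\begin{lem}\label{L:stable}
\begin{enumerate}
\item Every locus contains a stable surface. It has $\rk+\rel$ classes, no periodic surface in the locus has more, and its circumferences are subject to no linear relations other than \eqref{E:area}.
\item If $\Delta(\sigma)\ne0$, then the locus contains a stable surface on which $\sigma$ is a saddle connection crossing only one class. The gradient of this class is parallel to $\Delta(\sigma)$.
\end{enumerate}
\end{lem}
\begin{proof}
If a periodic $Y$ is not stable, some $v\in T_Y$ vanishes on all core curves but not on all edges. The old cylinders persist on $Y+i\eps v$ and no longer cover it. Lemma~\ref{L:SW} then gives a periodic surface with more classes. This process ends at a stable surface. A twist vector is orthogonal to $T_Y$ exactly when it lies in $R$, so the only relations are \eqref{E:area}. If there are $n$ classes, it follows that $\dim T_Y=n+(n-\rel(Y))$. This proves (1).

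For (2), make $\sigma$ horizontal. Perturb so that the only horizontal saddle connections are those that stay parallel to $\sigma$ on the locus. Their values of $\Delta$ are proportional to their lengths, so a real rel deformation collapses them simultaneously. Move the collapse to a stable surface and lift. A small generic imaginary rel deformation now opens one more class, which $\sigma$ crosses. The number of classes shows that the result is stable.
\end{proof}

\subsection*{Flattening}
To \emph{flatten} a set of classes, twist so that there are no vertical saddle connections and then shrink their heights to zero. If every component meets some other class, the result lies in the same locus. A marked point of a flattened cylinder \emph{lands} on the first surviving circle met by each of its vertical separatrices.

We may choose the twist so that a separatrix from one circle of a cylinder crosses a prescribed edge of the other circle. Flattening all but one class of a prime limit gives a one-class surface.

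\begin{lem}[Overcollapse Lemma]\label{L:over}
Let $D$ be a class on a horizontally periodic limit and let $\rho\in R$. For $j\in D$, the maximum of $\rho$ on the top of $j$ minus its minimum on the bottom is proportional to $\eta_j$.
\end{lem}
\begin{proof}
On $Y-i\eps\rho$ the height of $j$ has dropped by $\eps$ times this quantity. The new standard shear is still dual to a multiple of $c_D$, so it is a multiple of $u_D$.
\end{proof}

\section{The Balancing Lemma}\label{S:balance}

Let $Y$ be a horizontally periodic limit, lifted to $\M$. Let $\gamma_p$ be the lift of a small loop around a marked point $p$ of $Y$. Let $\rho^p\in R$ be the vector dual to $w_p$ under $Q$.

\begin{lem}[Balancing Lemma]\label{L:balance}
For every $v\in T$, the function $p\mapsto v(\gamma_p)/a_p$ lies in $R$. With suitable orientations, $v(\gamma_p)=a_p\,\iota(v,\rho^p)$.
\end{lem}
\begin{proof}
In the space of multi-scale differentials \cite{BCGGM}, the collapsing path converges to a point with two levels and no horizontal nodes. The top level is $Y$. The vanishing cycles are those $\gamma_p$ that surround a shrunken part, and $\gamma_p$ has $a_p$ prongs. The other $\gamma_p$ are null-homologous.

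Since $\M$ is algebraic, there is a holomorphic disc through this point in the closure of the given branch. Its monodromy is a multitwist about the $\gamma_p$ with exponents proportional to $1/a_p$. The space $T$ is invariant under a power of it, hence under its logarithm; see \cite{Be} and \cite[Theorem 1.2]{BDG}. Thus
\[ \nu(v)=\sum_p\frac{v(\gamma_p)}{a_p}\,\gamma_p^*\in T . \]
This class vanishes on the shrunken part, and on $Y$ it is the coboundary of the stated function, up to sign. The function is normalized because $\sum v(\gamma_p)=0$ on each component. Finally, for $\rho\in R$ we have $Q(\nu(v),\rho)=\sum_p\rho_p\,v(\gamma_p)=\iota(v,\rho)$. Take $\rho=\rho^p$.
\end{proof}

\begin{coro}[Flux Formula]\label{C:flux}
Let $K$ be a connected component of the union of the edges of a chamber. Let $w_K$ be its weight and $A_K=\sum_{p\in K}a_p$. For each class $D$,
\[ A_K\langle w_K,s_D\rangle=\sum_{\substack{j\in D\\ \text{top of $j$ in }K}}\kappa_j-\sum_{\substack{j\in D\\ \text{bottom of $j$ in }K}}\kappa_j . \]
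In particular $D$ borders $K$ unless $w_K$ is orthogonal to $s_D$.
\end{coro}
\begin{proof}
Choose $v\in T$ on which $c_D$ is $1$ and the circumferences of all other classes of the lift vanish. Up to a global sign, the right side $f_K$ equals $\sum_{p\in K}v(\gamma_p)$. Elements of $R$ are constant on $K$, so by Lemma~\ref{L:balance} the function $f_K/A_K$ lies in $R$. Its product with $\rho\in R$ under $Q$ is $\sum_Kf_K\rho_K=\sum_j\kappa_j\eta_js_D(\rho)=s_D(\rho)$. So it is the vector dual to $s_D$.
\end{proof}

Let $Y$ be a collapse of $Y'$ in which just one class $S$ shrinks. Suppose that $S$ is not neutral and that all shrinking edges have lengths proportional to $c_S$ on $T_{Y'}$. We then call $S$ a \emph{spare} over $Y$. The map $\rho\mapsto\rho-s_S(\rho)u_S$ identifies $R_{Y'}$ with $R_Y$ and preserves the gradients of the other classes. A half-turn reverses $s_S$.

\begin{coro}\label{C:spare}
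Let $S$ be a spare over a chamber $Y$, and let $p$ be a point of $Y$. If $\langle w_p,s_S\rangle>0$, then an even number of half-turns brings a short edge into any prescribed upper corner at $p$. If $\langle w_p,s_S\rangle<0$, the same holds for lower corners. In either case some number of half-turns brings a short edge into any prescribed corner at $p$.
\end{coro}
\begin{proof}
Let $b_pc_S$ be the total length of the short edges in upper corners at $p$, minus that in lower corners. If $v\in T_{Y'}$ has $c_S(v)=1$, then $b_p=v(\gamma_p)$ up to a global sign. So $b_p/a_p$ lies in $R_Y$.

In the sum $\sum b_p\rho_p$, an edge with surviving cylinders on both sides contributes zero. The remaining terms add up to $\sum_{j\in S}\kappa_j\eta_js_S(\rho)=s_S(\rho)$. Hence $b_p=a_p\langle w_p,s_S\rangle$. So a corner of the stated kind contains a short edge, and half-turns move that edge around $p$.
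\end{proof}

\section{Changing Circumferences and Heights}\label{S:moves}

\begin{lem}[Moving Lemma]\label{L:move}
Let $Y$ be stable and let $c$ be a generic positive solution of \eqref{E:area}. Then the locus of $Y$ contains a stable surface with circumferences $c$ and with the same cylinders, whose circles have the same weights as before. On the surfaces so obtained, the edge lengths are given by finitely many linear functions of $c$.
\end{lem}
\begin{proof}
Move the circumferences along a generic segment. When it meets a facet of the length cone, all classes survive, and a half-turn at that collapse leads to a stable surface on the other side. The shrinking edges have $\Delta=0$, so no circle changes its weight. It remains to see that only finitely many cells occur.

Letting all heights tend to infinity turns our surfaces into differentials with simple poles. By \cite[Theorem 1.2]{Be} these lie in an algebraic variety whose tangent space is the restriction of $T_Y$ to the edges. By stability, the residues $c_D$ give local coordinates on its normalization. The set where they are real is semialgebraic, so it has finitely many connected components. Each cell fills one such component, because leaving the cell collapses an edge.
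\end{proof}

Given a flag of faces of the cone of nonnegative solutions of \eqref{E:area}, the finiteness lets us choose $c$ so close to the flag that each of its faces gives a face of the length cone of the same dimension. We call this making classes \emph{small} in a prescribed order. To \emph{discard} classes is to make them small and collapse them.

Now let $D$ be a class on a stable surface with $s_D\ne0$. Flattening $D$ gives a \emph{wall}, where every edge has $\Delta\in\R s_D$. To \emph{cross} the wall, add $i\eps y$ with $y\in R$ and $s_D(y)<0$. Thin cylinders open along the edges with $\Delta\ne0$. By Lemma~\ref{L:stable} they form a single class $D'$, whose gradient is a negative multiple of $s_D$, and the surface is again stable.

By Lemma~\ref{L:over}, the gradient of any other class $X$ becomes $s_X+a_Xs_D$ with $a_X\ge0$. Here $a_X\eta_js_D$ is the sum of the ranges of the weights on the two circles of $j\in X$ at the wall. We say that $X$ is \emph{attacked} if $a_X>0$. A class that shares an edge with $D$ is attacked for a suitable twist.

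A \emph{circuit} is a minimal set of classes whose gradients satisfy a positive linear relation. It is \emph{spanning} if these gradients span $R^*$.

\begin{lem}[Circuit Lemma]\label{L:circuit}
The locus of a prime limit contains a stable surface with a spanning circuit.
\end{lem}
\begin{proof}
Choose a stable surface and a circuit $Z$ whose span $V$ has the largest possible dimension. Suppose that $V\ne R^*$. Subject to this choice, minimize the distance in the graph of classes from $Z$ to a class $D$ with $s_D\notin V$. Let $X$ follow $D$ on a shortest path to $Z$. Cross the wall of $D$ so that $X$ is attacked.

If $X\in Z$, then $Z\cup\{D'\}$ is a circuit spanning $V+\R s_D$. Otherwise neither $Z$ nor any later class on the path is attacked. The class following $X$ on the path now shares an edge with $X$ or with $D'$, and both have gradient outside $V$. Each case contradicts our choice.
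\end{proof}

Suppose that a stable surface has a spanning circuit $Z$. If some classes outside $Z$ are discarded, the rel space does not change. If moreover no remaining class is neutral and the circumferences are generic, then the result is prime. This follows from \eqref{E:area}, since $Z$ cannot be split and its gradients span those of the other classes.

\section{Limits with Three Dimensions of Rel}\label{S:three}

We first treat weights in a very special position. We then use Euler's formula and the Balancing Lemma to reduce to this case and one other.

\begin{lem}[Axes Lemma]\label{L:axes}
Let $Y$ be a prime limit with $k=\rel(Y)\ge2$ whose weights lie on $k$ mutually orthogonal lines through $0$. Then the weights of each component lie in a set $\{0,\pm e_1,\dots,\pm e_k\}$, where the $e_i$ are a basis of $R^*$.
\end{lem}
\begin{proof}
Fix a component. Its weights span $R^*$, since it meets every class. Let $e_i$ be a longest weight on the $i$th line, and call $|\lambda|$ the \emph{size} of $\lambda e_i$.

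\step{Step 1.} Suppose that a saddle connection $\sigma$ joins nonzero weights on different lines. By Lemma~\ref{L:stable}, some chamber has a class with gradient parallel to $\Delta(\sigma)$. By the Flux Formula, every nonzero weight on either line is an end of a cylinder of this class. So segments parallel to $\Delta(\sigma)$ match the nonzero weights on the two lines, and they match longest with longest. Hence the ends of $\sigma$ have the same size.

\step{Step 2.} Suppose that two points of nonzero weight are joined by a horizontal path that passes only through points of weight zero, with angle $\pi$ above each. We claim that they have the same size. If they lie on different lines, a small rel deformation raising both turns the path into a saddle connection, and Step 1 applies.

Otherwise shear so that there are no vertical saddle connections. Flow along $iy$, where $0\ne y\in R$ vanishes on their common line. Vertical separatrices are dense, so there is a first time when some points reach the path. Their weights lie on other lines.

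If one of them arrives from above, then just before this time the lowest point above the path is joined to both ends by saddle connections, and Step 1 applies. When the path is a single saddle connection, this argument works from either side. This proves the claim for all saddle connections. In the remaining case all the points arrive from below. Just afterwards they form, with the two ends, a chain of saddle connections. This proves the claim. The same holds with ``below'' in place of ``above'', so the nonzero weights on any circle have the same size.

\step{Step 3.} Flatten the neutral classes of a stable surface. By Step 2 each cylinder has a size, namely that of its nonzero ends. It suffices to compare two cylinders that share an edge of weight zero. Flatten the class of the first so that a separatrix from its far end crosses this edge.

If the two classes differ, that point lands on the second cylinder and is joined to its far end by a saddle connection. If they are the same, the separatrix goes on to the far circle of the second cylinder. The cylinder beyond that circle is in another class, since otherwise its ends would have different sizes. So the point lands on a circle that carries the weight of the far end of the second cylinder. In both cases Step 2 applies.
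\end{proof}

Let $W$ be a wall with generic circumferences, whose edges have $\Delta\in\R s$. Real rel deformations change the lengths of the edges with $\Delta\ne0$. Moving in the two possible directions, we reach collapses $W^+$ and $W^-$, the \emph{ends} of $W$. Both have rel space $R'=\ker s$.

Fix one end. A point of $W$ is \emph{involved} if it lies on a shrinking edge. The points of the end that arise from shrinking edges are also called involved. Let $U$ be the space of $\rho\in R'$ that, normalized on $W$, vanish at all involved points and are also normalized on each component of the end.

\begin{lem}[Two Ends Lemma]\label{L:ends}
\begin{enumerate}
\item A function on the attacked cylinders that is constant on each component of $W^+$ and of $W^-$ is constant on each component of $W$.
\item The weight of an uninvolved point is orthogonal to $s$.
\item If $\xi\in R'$ is orthogonal to $U$, then $\xi$ is constant on the uninvolved points of each component of the end.
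\end{enumerate}
\end{lem}
\begin{proof}
Cut $W$ along the edges with $\Delta\ne0$. Each piece stays connected at both ends. Each such edge has attacked cylinders on both sides, and it survives at one of the ends at least, because its length is a nonconstant affine function. This gives (1).

An uninvolved point $z$ has the same loop $\gamma_z$ and the same cone angle on $W$ as at the end. By Lemma~\ref{L:balance} and the nondegeneracy of $\iota$ on $T$, the vector $\rho^z$ is the same for both limits. In particular it lies in $R'$, which is (2).

Let $Q'$ be the quadratic form of the end. Let $\alpha$ run over the connected components of the union of the shrinking edges, and let $n_\alpha>0$ be the number of edges of $\alpha$. Collapsing $\alpha$ lowers the total cone angle by $2\pi n_\alpha$. So for $\rho\in R'$, normalized on $W$,
\[ Q(\rho)-Q'(\rho)=\sum_\alpha n_\alpha\rho_\alpha^2+\sum_iA_i\,m_i(\rho)^2 . \]
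Here $2\pi A_i$ is the total cone angle of the $i$th component of the end, and $m_i(\rho)$ is the mean of $\rho$ there. Thus $U$ is the kernel of $Q-Q'$.

If $z$ and $z'$ are uninvolved points in one component of the end, then $\rho^z-\rho^{z'}$ represents the functional $\xi\mapsto\xi_z-\xi_{z'}$ on $R'$ for both $Q$ and $Q'$. So it lies in $U$, which gives (3).
\end{proof}

\begin{lem}\label{L:euler}
The locus of a prime limit of rank one and rel three contains a stable surface and a wall at which one of the other three classes is not attacked.
\end{lem}
\begin{proof}
Take a one-class surface $Y$ with class $C$ and no vertical saddle connection. For small $y\in R\setminus\{0\}$, the surface $Y+iy$ consists of $C$ and some thin classes. Since the rank is one, the vectors of $T_Y$ that vanish on $c_C$ form the space $\R u_C\oplus R$. So the heights of the thin classes are coordinates on the space of twist vectors in $R$. Hence the $y$ that give a fixed cylinder diagram form a simplicial cone, whose faces are obtained by flattening thin classes. These finitely many cones triangulate the sphere in $R$.

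By Euler's formula, some ray lies in at most five three-dimensional cones. In each of these, one thin class $E$ survives on the ray, and two others, $X$ and $D$, do not. Suppose that in all of these cones, $D$ attacks $X$ with a coefficient $a>0$ and $X$ attacks $D$ with a coefficient $a'>0$.

Let $\eta_X$ and $\eta_D$ be the smallest of the numbers $\eta_j$ in the two classes. A nonzero range of weights spans at least one flattened cylinder. Hence $a\eta_X\ge\eta_D$ and $a'\eta_D\ge\eta_X$, and so $aa'\ge1$.

Use $(s_X,s_D)$ as coordinates on the quotient of $R$ by the ray. The cone becomes the positive quadrant, and its two neighbors reach to the vectors $(a,-1)$ and $(-1,a')$. As $aa'\ge1$, any three consecutive cones cover an angle of at most $\pi$. This forces at least six cones around the ray, a contradiction.
\end{proof}

\begin{thm}\label{T:three}
Every component of a prime limit with rel at least three has field $\Q$.
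\end{thm}
\begin{proof}
Suppose not, and take a one-class surface with a $\Q$-junction. As in Lemma~\ref{L:norel}, we can lower rel by collapses that keep the junction. So we may assume that the limit $Y$ has rel three.

Choose a stable surface with a spanning circuit, and make the other classes small. Discarding them gives a prime limit of rank one. Apply Lemma~\ref{L:euler} to it and lift. We get a wall $W$ in the locus of $Y$, and four classes $C,E,X,D$ whose gradients form a spanning circuit, where $D$ has been flattened. Neither $X$ nor any small class is attacked. Put $s=s_D$.

Modulo $s$, the gradients of $C,E,X$ satisfy a unique relation
\begin{equation}\label{E:three}
b_Cs_C+b_Es_E+b_Xs_X=0,\qquad b_C,b_E,b_X>0 .
\end{equation}
The two ends of $W$ are stable. They are prime, because $C,E,X$ form a spanning circuit and the edges of the small classes survive.

\step{The space $U$ is nonzero at each end.} Choose $\xi\in R'$ with $s_C(\xi)<0$ and $s_E(\xi)<0$. Consider an involved point of an end. The shrinking is done by a rel vector, which vanishes on the loop around this point. So there are short edges in both its upper and its lower corners. The cylinders bordering them are attacked, so they lie in $C$ or $E$. Following them, we reach points where $\xi$ is smaller and points where it is larger.

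Therefore, on each component, $\xi$ attains its maximum and its minimum only at uninvolved points. Since $\xi$ is not constant there, Lemma~\ref{L:ends}(3) gives $U\ne0$.

\step{The case $U=R'$ at one end.} Then the involved points of $W$ have weights on $\R s$, and the others have weights in $s^\perp$. In the chamber next to $W$, some gradient in the circuit is neither parallel nor orthogonal to $s$. Let $s'$ be its projection to $s^\perp$. The cylinders of its class join weights on $\R s$ to weights on $\R s'$. By the Flux Formula, all other weights in $s^\perp$ are orthogonal to $s'$.

So Lemma~\ref{L:axes} applies to $Y$. The heights in a class are then commensurable on each component, and the field is $\Q$.

\step{The case $\dim U=1$ at both ends.} Fix an end $Y'$. We claim that, on each component of $Y'$, the numbers $\eta_j/b_C$ for $j\in C$ and $\eta_j/b_E$ for $j\in E$ are commensurable. Given this, Lemma~\ref{L:ends}(1) shows that they are commensurable on each component of $Y$, which finishes the proof.

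Let $x\in R'$ span the orthogonal complement of $U$. By Lemma~\ref{L:ends}(3), $x$ has a single value $q_i$ on the uninvolved points of the $i$th component. The points on the circles of $X$ are uninvolved, so $s_X(x)=0$. Flatten $X$ in $Y'$ so that no small class is attacked. This gives a second wall, whose ends have rel space $\R x$. Its involved points have $x=q_i$.

Suppose that the space $U$ of an end of the second wall is nonzero. By Lemma~\ref{L:ends}(2) each component of $Y'$ has involved points, so every $q_i$ is zero. The weights of $Y'$ then lie on two orthogonal lines, the annihilators of $x$ and of the original $U$. By Lemma~\ref{L:axes}, on each component the vectors $\eta_js_C$, $\eta_js_E$, $\eta_js_X$ lie in a lattice. The relation among any three of them, one from each class, is therefore rational. Comparing with \eqref{E:three} proves the claim.

Suppose instead that this space is zero at both ends of the second wall. Then on each component of either end, $x$ takes at most one value other than $q_i$. Every cylinder of $C$ or $E$ has a circle with such a value, because $s_C(x)$ and $s_E(x)$ are nonzero. Its other circle must have the value $q_i$.

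Each component of either end contains cylinders of both $C$ and $E$, and only these classes are attacked. So Lemma~\ref{L:ends}(1) shows that this second value is constant on each component of $Y'$. Hence $\eta_j|s_C(x)|$ and $\eta_j|s_E(x)|$ are all equal there. Since $b_Cs_C(x)=-b_Es_E(x)$, the claim follows.
\end{proof}

\begin{coro}\label{C:four}
If $\M$ is not arithmetic, then every prime limit has rel at most three.
\end{coro}
\begin{proof}
Suppose that $Y$ is prime with $\rel(Y)\ge4$. We may take $Y$ to be a one-class surface. Lift it to $\M$ and flatten the small cylinders. Then $Y$ lies on a face of the cell of a one-class surface of $\M$.

That surface has a $\Q$-junction $e$. Choose a face that contains $Y$, has at most one more dimension, and on which $e$ has positive length. This face gives a prime limit with a nonarithmetic component. Enlarging $T_Y$ by one dimension lowers the dimension of its radical by at most one, so Theorem~\ref{T:three} is contradicted.
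\end{proof}

Theorem~\ref{T:three} and Corollary~\ref{C:four} prove Main Theorem~\ref{M2}.

\section{Finding Spare Cylinders}\label{S:spares}

A collapse may disconnect a wild surface into components that are not wild. In this section we shrink many classes while avoiding this.

\begin{lem}[Neutral Class Lemma]\label{L:neutral}
Let $Y$ be a prime, wild, stable limit. Suppose that it has rel zero and at least two classes, or that it has positive rel, a spanning circuit and a neutral class. Then there is a prime wild limit with rel one larger and rank one smaller.
\end{lem}
\begin{proof}
Let $Z$ be the set of classes that are not neutral or, if the rel is zero, any single class. Fix $C\in Z$. Make the other classes small. The collapse $Y_0$ on which only $Z$ survives is prime.

Some edge joins $Z$ to another class. Choose a face $Y_1$ of the length cone that contains $Y_0$, has one more dimension, and on which this edge survives. It is prime, since a second factor could be scaled independently. Flatten the classes of $Y_1$ outside $Z$, let $G$ be one of them, and lift to the locus of $Y$.

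The vector $u_G$ is no longer a twist vector, so it changes the lengths of some edges. Moving along $\pm u_G$ from a generic point, we reach two collapses of codimension one. Only neutral classes were flattened, so all edges have $\Delta=0$. Both collapses therefore have the required rel and rank.

The edges that shrink at either collapse are not among the short edges added by the lift. So they have cylinders of $Z$ on both sides. Cut along them. Every piece contains a cylinder of $Z$, hence a whole component of $Y_0$, hence a cylinder of $C$. So both collapses are prime. Each cut edge survives at one of them. If neither were wild, the scales of adjacent pieces would agree, and $Y$ would not be wild.
\end{proof}

\begin{prop}\label{P:tower}
Suppose that $\M$ is wild and $r\ge25$. Then there are horizontally periodic limits $Y_0,\dots,Y_{10}$ of rel one such that $Y_0$ is prime and wild, and each $Y_l$ with $l\ge1$ has a spare $S_l$ over $Y_{l-1}$.
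\end{prop}
\begin{proof}
Consider the prime wild limits with $\rk+\rel=r$; the surfaces of $\M$ are examples. Choose one, $N$, with the largest rel. By Theorem~\ref{T:three} and Lemma~\ref{L:neutral}, its rel is one or two. Take $N$ to be stable, with a spanning circuit $Z$. By Lemma~\ref{L:neutral} no class is neutral.

Make the classes outside $Z$ small in some order. This gives limits $N_0,\dots,N_n=N$, each with a spare over the one before. Fix $y\in R$ on which no gradient vanishes. By half-turns we may assume that $s_S(y)>0$ for every spare $S$. Then, by \eqref{E:area}, every face of the length cone that contains $N_0$ is prime.

We claim that some such face $Y$ is wild and has at most three more dimensions than $N_0$. If $N_0$ is wild this is clear. Otherwise let $N_l$ be the first wild limit, and measure scales with a class $C\in Z$. There are two cylinders of $N_{l-1}$, in components of different scales, that are joined by a path through the shrinking part of $N_l$.

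Choose a face of the length cone of $N_{l-1}$ that contains $N_0$, has at most two more dimensions, and on which the classes of these two cylinders survive. This face is prime. So on it each of the two cylinders is connected to a cylinder of $C$, which has the scale of its component of $N_{l-1}$. Enlarge the face by one dimension so that the $l$th spare survives. All shrinking edges of $N_l$ are proportional to its circumference, so the path survives too. This proves the claim.

A facet that contains $Y$ and on which all classes survive would give a prime wild limit with $r$ classes and larger rel. So every facet containing $Y$ has the form $c_S=0$ for a spare $S$. These circumferences are independent coordinates. Hence at most three spares survive on $Y$, and at least $r-6\ge19$ do not. Any of the latter can be put back over $Y$, in any order, as successive spares. If $\rel(N)=1$ we are done.

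Suppose that $\rel(N)=2$. Flatten $Y$ to a generic one-class surface, and let $e$ be a $\Q(\sqrt5)$-junction. The real rel plane through this surface meets the cell in a polygon. Each side is a collapse of rel one, and $e$ shrinks on at most one side. So $e$ survives on two sides that are not parallel.

The shrinking edges of these two sides have nonparallel values of $\Delta$. For one of the sides, at least ten of the spares have gradients not parallel to that value. Let $Y_0$ be this side. Put back those ten spares, each much smaller than the one before. Move along real rel toward $Y_0$ until a facet of the resulting cell is reached. This facet is $Y_{10}$. The ten classes are not neutral on it, and shrinking them in turn gives the other $Y_l$.
\end{proof}

\section{The Golden Lemma}\label{S:golden}

When the rel is one, we fix $y$ spanning $R$ and regard weights and gradients as real numbers.

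\begin{lem}[Golden Lemma]\label{L:golden}
Fix a wild component of a prime limit of rel one, and fix $u\in\R$. On some surface of the locus, this component has a saddle connection whose ends have distinct weights, both greater than $u$ or both less than $u$.
\end{lem}
\begin{proof}
Suppose not. We work only in the given component and subtract $u$ from all weights. The \emph{size} of a weight is its absolute value.

Positive weights on opposite circles of a cylinder are equal, since the points are joined by a saddle connection. Positive weights on one circle are also equal, since otherwise a small imaginary rel deformation would open a thin cylinder with two distinct positive ends. The same holds for negative weights.

In a chamber without neutral classes, each cylinder is therefore of one of two kinds. It is \emph{full of type $\{p,q\}$} if its ends have opposite signs and sizes $p$ and $q$. It is a \emph{half of size $p$} if one end has weight zero and the other, its \emph{outer} end, has size $p$. A half \emph{sees $q$} if, after flattening some classes whose gradients have the opposite sign, its outer circle carries a weight of the opposite sign and of size $q$.

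\step{Step 1: adjacent cylinders.} Work in such a chamber. At a nonzero weight, all cylinders with positive gradient lie on one side and all those with negative gradient on the other. So some class has nonzero flux there. By the Flux Formula, \emph{every} class borders each component $K$ of the union of the edges that has nonzero weight.

Next, flatten one or two classes so that a separatrix from a far end crosses a given shared edge. This shows the following.
\begin{itemize}
\item Two full cylinders that share an edge have the same type.
\item A half of size $q$ that shares an edge with a full cylinder of type $\{p,q\}$ sees $p$.
\item Two halves on the same side of zero that share an edge have the same size.
\item If halves of sizes $p$ and $q$ on opposite sides of zero share an edge, then some cylinder is full of type $\{p,q\}$ or is a half of size $q$ that sees $p$.
\end{itemize}
In the last case, the cylinder in question is the one on which the separatrix from the outer end of size $p$ lands.

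\step{Step 2: the ratio of a class.} On any horizontally periodic surface put
\[ \ell_j^+=\max_{\text{top of }j}w-\min_{\text{bottom of }j}w,\qquad \ell_j^-=\max_{\text{bottom of }j}w-\min_{\text{top of }j}w . \]
Suppose that both are positive. By Lemma~\ref{L:over}, the ratio $\theta=\ell_j^-/\ell_j^+$ depends only on the class. Changing the sign of $y$ inverts it. Let $\Theta$ be the set of ratios greater than one that occur for either sign. This set is finite, because there are finitely many weights.

A small imaginary rel deformation makes the two weights in $\ell_j^+$ the ends of $j$. If $j$ becomes full, then $\theta\le1$ by the first remarks of the proof. If it becomes a half of size $q$, then
\begin{equation}\label{E:theta}
\theta=\delta+p/q,\qquad \delta\in\{0,1\},
\end{equation}
where $p\ge0$ is the size of the weight of opposite sign that its outer circle carried, if any.

\step{Step 3: $\Theta\subset\Q(\sqrt5)$.} Let $\theta\in\Theta$ be the ratio of a class $X$. Deform as in Step 2 and flatten the neutral classes. All cylinders of $X$ are halves. By Step 1, one of them has the largest size $q$ of any weight. So \eqref{E:theta} gives $\theta=1+p/q$ with $0<p\le q$. In particular $\Theta\subset(1,2]$.

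Suppose that $p<q$. Between this half and the point of size $p$, the deformation inserted a full cylinder of type $\{p,q\}$ or two halves of sizes $q$ and $p$. By Step 1, either some half of size $p$ sees $q$, or there is a full cylinder of type $\{p,q\}$.

In the second case let $K$ contain its end of size $p$. Then $X$ borders $K$, so $K$ borders a half. As $K$ is connected, some half shares an edge of $K$ with a full cylinder of this type. So in both cases a half of size $p$ sees $q$. By \eqref{E:theta} and the bound $\Theta\subset(1,2]$, its ratio is $q/p=1/(\theta-1)$.

Thus $f(\theta)=1/(\theta-1)$ maps $\Theta\setminus\{2\}$ into $\Theta$. An orbit that reaches $2$ is rational. Any other orbit is periodic, because $f$ is injective and $\Theta$ is finite. The only positive periodic point of this M\"obius transformation is the golden ratio.

\step{Step 4: conclusion.} If a half of size $q$ sees $p$, then by \eqref{E:theta} and Step 3 we have $p/q\in\Q(\sqrt5)$. Take a chamber without neutral classes. If all its cylinders are full, they have the same type. Otherwise each full cylinder is joined to a half through full cylinders of its own type $\{p,q\}$, so again $p/q\in\Q(\sqrt5)$.

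By Step 1, in either case the differences of the end weights of any two adjacent cylinders have ratio in $\Q(\sqrt5)$. So the heights in a class have ratios in $\Q(\sqrt5)$. The moduli are commensurable, so the component is not wild.
\end{proof}

\section{Orbit Closures of Large Rank}\label{S:proof}

\begin{proof}[Proof of Main Theorem~\ref{M1}]
Suppose that $r\ge25$ and $\kk(\M)\not\subset\Q(\sqrt5)$. By Lemma~\ref{L:norel} we may assume that $\M$ has no rel. We will construct a prime limit with rel four, contradicting Corollary~\ref{C:four}.

Take $Y_0,\dots,Y_{10}$ from Proposition~\ref{P:tower}, and fix a wild component of $Y_0$. Whenever we move one $Y_l$ in its locus, we lift the move to the later ones. Passing from $Y_0$ to $Y_l$ changes the normalization of weights. So there are constants $m_l$, with $m_0=0$, such that a weight $w$ in our component becomes $w-m_l$ on $Y_l$. Call a cylinder \emph{off-center at level $l$} if its two end weights on $Y_l$ are distinct and have the same sign.

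\step{Step 1: a class that is often off-center.} By Lemmas~\ref{L:golden} and~\ref{L:stable}, the locus of $Y_0$ has a stable surface with a cylinder in our component that is off-center at level $0$. Let $u$ be its end weight nearer to zero. By the Flux Formula, its class has both a cylinder ending at weight $u$ and a cylinder starting there. So this class contains an off-center cylinder at every level with $m_l\ne u$.

Applying the same two lemmas to $u$, we get another stable surface and a class that contains an off-center cylinder at every level with $m_l=u$. Hence one of the two classes contains an off-center cylinder at four of the seven levels $3,\dots,9$. Call it $D$, and move $Y_0$ to the corresponding stable surface.

Choose the sign of $y$ so that $s_D>0$. Let $C$ be a class of $Y_0$ with $s_C<0$.

\step{Step 2: placing edges on $D$.} By half-turns make the gradients of $S_1,S_2,S_3$ positive. Apply Lemma~\ref{L:move} to $Y_3$ to make $D$ small. This is possible because of $C$ and $S_1$, and it does not change the end weights of any cylinder.

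Now take $l=3,\dots,9$ in turn, and make the gradient of $S_{l+1}$ positive. At each of the four good levels, an off-center cylinder of $D$ has a bottom circle of positive weight or a top circle of negative weight. By Corollary~\ref{C:spare}, an even number of further half-turns puts a short edge of $Y_{l+1}$ on that circle.

On $Y_{10}$ this gives an edge of $D$ whose length is a positive multiple of $c_{S_{l+1}}$ plus a combination of later circumferences. Counting $c_D$ itself, the lengths of the edges of $D$ span a space of linear functions of dimension at least five.

Let $\mathcal S=\{D,S_4,\dots,S_{10}\}$. All these classes have positive gradient. Apply the Flux Formula on $Y_{10}$ at a largest weight. It gives:
\begin{itemize}
\item[$(*)$] each class in $\mathcal S$ has a cylinder on whose top $y$ attains its maximum over the component.
\end{itemize}
This property persists, for the surviving classes, under collapses and under Lemma~\ref{L:move}.

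\step{Step 3: the first collapses.} Consider the faces of the length cone of $Y_{10}$ that contain the face where $\mathcal S$ shrinks, and on which all classes survive. Choose a minimal one. Let $N$ be the corresponding limit and $k$ its codimension.

By minimality, the projection of this face to the coordinates $(c_X)_{X\in\mathcal S}$ is the intersection of the nonnegative orthant with a subspace $L$ of codimension $k$. The rel space of $N$ is $\R y\oplus R_1$, where
\[ R_1=\Big\{\sum_{X\in\mathcal S}\eps_Xu_X:\ (\eps_X)\perp L\Big\} . \]
Call a class \emph{transverse} if its gradient is nonzero on $R_1$. Only classes in $\mathcal S$ can be transverse. The gradients of all classes that are not transverse are parallel.

If we discard the classes of $Y_0$ other than $C$ and $D$, then $C$ is the only class whose gradient is not positive on $y$. By \eqref{E:area} the result is prime, and it has rel $1+k$. Corollary~\ref{C:four} gives $k\le2$.

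The coordinate axis of each class in $\mathcal S$ that is not transverse lies in $L$. The edges of $D$ vanish wherever $c_D$ does on the closed face. They also span a space of dimension at least $5-k\ge3$ on $L$. It follows that $D$ is transverse, for otherwise they would all be multiples of $c_D$. In particular $k\ge1$.

These edges therefore vanish on the axes just mentioned. If there are $n$ transverse classes, this gives $n-k\ge5-k$, so $n\ge5$.

\step{Step 4: the remaining collapses.} By \eqref{E:area}, the gradients of the transverse classes positively span $R_1^*$. By Steinitz's theorem, a subset $B$ of at most $2k$ of them does so. The gradients of $B\cup\{C,S_1\}$ then positively span the dual of the whole rel space.

Since $5-2k\ge3-k$, there are transverse classes $P_1,\dots,P_{3-k}$ outside $B$. Put $O_1=S_2$ and $O_2=S_3$. By Lemma~\ref{L:move}, we can keep $B\cup\{C,S_1\}$ large, make $P_1,O_1,\dots,P_{3-k},O_{3-k}$ successive spares in this order, and discard all other classes. The limit formed by the large classes is prime by \eqref{E:area}.

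Take $i=1,\dots,3-k$ in turn, and consider the limit over which $O_i$ is a spare. Let $K$ contain the top of the cylinder of $P_i$ given by $(*)$. Every class above $K$ has gradient negative on $y$, and no such class lies below $K$. Such a class is $C$, or else $O_1$ after a half-turn, so its gradient is parallel to $s_{O_i}$.

By the Flux Formula, $\langle w_K,s_{O_i}\rangle\ne0$. By Corollary~\ref{C:spare}, half-turns of $O_i$ put a short edge on the top of that cylinder of $P_i$.

Now stay in the resulting cell, and start at a point where each spare is far smaller than the one before. Take $i=3-k,\dots,1$ in turn, and decrease $c_{P_i}$, keeping the other small circumferences fixed. The edge just placed on $P_i$ keeps its length. So we reach a facet while $c_{P_i}$ is still at least a fixed multiple of $c_{O_i}$, and we continue within that facet.

In the end we reach a face of codimension $3-k$ on which all classes survive. Its limit has rel $(1+k)+(3-k)=4$.

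This limit is prime. Otherwise some set of the classes $P_i$ and $O_i$ would share no edge with the rest, and would satisfy \eqref{E:area} on its own. For the least $i$ that occurs in this set, the terms of $P_i$ and $O_i$ dominate the sum. They cannot cancel, because $P_i$ is transverse and $O_i$ is not, so their gradients are linearly independent. This contradicts Corollary~\ref{C:four} and completes the proof.
\end{proof}

\begin{thebibliography}{BCGGM}
\bibitem[Ap1]{Ap} P. Apisa, \emph{$\GL_2\R$ orbit closures in hyperelliptic components of strata}, Duke Math. J. 167 (2018).
\bibitem[Ap2]{ApCR} P. Apisa, \emph{Invariant subvarieties of minimal homological dimension, zero Lyapunov exponents, and monodromy}, arXiv:2103.02133.
\bibitem[Ap3]{Ap0} P. Apisa, \emph{Billiards in right triangles and orbit closures in genus zero strata}, arXiv:2110.07540.
\bibitem[Ap4]{Ap3} P. Apisa, \emph{A short proof of the classification of higher rank invariant subvarieties in genus three}, arXiv:2409.07603.
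\bibitem[AA]{AA} P. Apisa and D. Aulicino, \emph{Algebraically primitive invariant subvarieties with quadratic field of definition}, arXiv:2404.10273.
\bibitem[AW]{AW} P. Apisa and A. Wright, \emph{High rank invariant subvarieties}, Ann. of Math. 198 (2023).
\bibitem[AEM]{AEM} A. Avila, A. Eskin and M. M\"oller, \emph{Symplectic and isometric $\mathrm{SL}(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).
\bibitem[BCGGM]{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \emph{The moduli space of multi-scale differentials}, arXiv:1910.13492.
\bibitem[Be]{Be} F. Benirschke, \emph{The boundary of linear subvarieties}, arXiv:2007.02502.
\bibitem[BDG]{BDG} F. Benirschke, B. Dozier and S. Grushevsky, \emph{Equations of linear subvarieties of strata of differentials}, arXiv:2011.11664.
\bibitem[CW]{CW} D. Chen and A. Wright, \emph{The WYSIWYG compactification}, arXiv:1908.07436.
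\bibitem[EMMW]{EMMW} A. Eskin, C. McMullen, R. Mukamel and A. Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. 33 (2020).
\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).
\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).
\bibitem[Fi]{Fi} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).
\bibitem[MMW]{MMW} C. McMullen, R. Mukamel and A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).
\bibitem[MiWe]{MiWe} Y. Minsky and B. Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).
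\bibitem[MW1]{MW} M. Mirzakhani and A. Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. 209 (2017).
\bibitem[MW2]{MWfull} M. Mirzakhani and A. Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. 167 (2018).
\bibitem[SY]{SY} P. Saldin and R. Yang, \emph{Rank 2 affine invariant subvarieties in $\mathcal H(6)$}, arXiv:2608.02855.
\bibitem[SW]{SW} J. Smillie and B. Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. 142 (2004).
\bibitem[Wr1]{Wfield} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).
\bibitem[Wr2]{Wcyl} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015).
\end{thebibliography}
\end{document}
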